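\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dZ}[1]{\langle #1\rangle}

\title{Nikodym Sets for Measures with Fourier Decay}
\author{Claude}
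\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study averages over the dilates of a measure in $\R^d$, $d\ge1$, under an
assumption on Fourier decay alone. Rubio de Francia proved that decay
$|\xi|^{-a}$ with $a>1/2$ gives $L^p$ bounds for the maximal operator, and
{\L}aba and Pramanik asked whether some $a<1/2$ also suffices. We show that
none does. For every function $\omega$ increasing to infinity there are a
probability measure $\mu$ with
$|\widehat\mu(\xi)|\lesssim\omega(|\xi|)|\xi|^{-1/2}$ and a Lebesgue-null set
which, for every $x\in\R^d$, contains $x+r\supp\mu$ for some $r>0$. The maximal
operator of $\mu$ is unbounded on every $L^p$ with $p<\infty$, and the density
theorem fails for $\mu$. A Salem set of dimension $s$ admitting such a null set
exists exactly when $s\le1$, and for $s<1$ the null set can have dimension less
than $d$.
\end{abstract}

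\maketitle
\tableofcontents

\section{Introduction}\label{section:introduction}

If $K\subset\R^d$ is compact with positive Lebesgue measure and $f$ is locally
integrable, then the mean of $f$ over $x+rK$ tends to $f(x)$ as $r\downarrow0$
for almost every $x$. Indeed, $x+rK$ fills a fixed proportion of a ball centred
at $x$, so Lebesgue's differentiation theorem applies. When $K$ is null, one
integrates against a probability measure $\mu$ on $K$ and studies the maximal
operators
\[
 \mathcal M_\mu f(x)=\sup_{r>0}\int|f(x+ry)|\,d\mu(y),\qquad
 M_\mu f(x)=\sup_{1\le r\le2}\int|f(x+ry)|\,d\mu(y).
\]
We call a Lebesgue-null set $E$ a \emph{Nikodym set for $K$} if for every
$x\in\R^d$ there is $r>0$ with $x+rK\subseteq E$. Such a set excludes every
$L^p$ bound for $\mathcal M_\mu$ with $p<\infty$, and large Hausdorff dimension
does not prevent it. A piece of the hyperplane $\{y_1=1\}$ has the Nikodym set
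$\mathbb Q\times\R^{d-1}$. On the line, M\'ath\'e constructed Cantor sets of
every dimension $s\in(0,1)$ with Nikodym sets of dimension $(1+s)/2$; see
\cite[Thm.~3.2]{Keleti}.

Positive results usually come from curvature. Stein \cite{Stein} and Bourgain
\cite{Bourgain} proved that the spherical maximal operator is bounded on
$L^p(\R^d)$ for $p>d/(d-1)$, $d\ge2$. Rubio de Francia \cite{RdF} showed that
curvature can be replaced by Fourier decay: if $\mu$ is compactly supported and
\begin{equation}\label{eq:decay}
 |\widehat\mu(\xi)|\le C(1+|\xi|)^{-a}
\end{equation}
with $a>1/2$, then $\mathcal M_\mu$ is bounded on $L^p(\R^d)$ for
$p>(2a+1)/(2a)$. Many measures with slower decay also have bounded maximal
operators. The circle has $a=1/2$. The helix has $a=1/3$, and its maximal
operator is bounded for $p>3$ \cite{BGHS,KLO}. If the supremum is taken only
over powers of two, every $a>0$ gives boundedness for all $p>1$ \cite{DRdF}.
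The recent counterexamples for that lacunary operator \cite{CHW,FWZ} concern
only the endpoint $p=1$.

No singular measure on the line satisfies \eqref{eq:decay} with $a>1/2$.
Nevertheless {\L}aba and Pramanik constructed random Cantor measures of every
dimension $s\in(2/3,1]$ with maximal operators bounded for $p>(2-s)/s$
\cite[Thms.~1.1 and 1.3]{LP}. Shmerkin and Suomala obtained $L^2$ bounds for
Ahlfors-regular Salem sets of every dimension $s\in(1/2,1)$
\cite[Thm.~1.3]{SS}. For certain Cantor measures of arbitrarily small
dimension, {\L}aba proved bounds with an arbitrarily small loss of derivatives
\cite[Thm.~2]{Laba}. None of these proofs rests on Fourier decay. {\L}aba and
Pramanik asked whether Rubio de Francia's theorem has an analogue for measures
on Salem sets, and specifically whether maximal estimates can be deduced from
\eqref{eq:decay} alone when $a<1/2$ \cite[\S1.3.2]{LP}. A density with a
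singularity $|y-y_0|^{a-1}$ at some $y_0\ne0$ shows that $p\ge1/a$ would be
needed, but to our knowledge nothing excluded large $p$.

\medskip\noindent\emph{The threshold.}\
We answer the question in the negative, for every $a<1/2$ and in every
dimension. Any unbounded loss against $|\xi|^{-1/2}$ already permits a Nikodym
set, even when the measure satisfies an almost optimal ball condition.

\begin{theoremA}[sharpness of the exponent $1/2$; Theorem~\ref{thm:threshold}
and Corollary~\ref{cor:maximal}]
Let $d\ge1$ and let $\omega:[1,\infty)\to[1,\infty)$ be nondecreasing and
unbounded. There is a probability measure $\mu$ on $[1,2]^d$ such that
\begin{equation}\label{eq:A}
 |\widehat\mu(\xi)|\le C\,\frac{\omega(|\xi|)}{|\xi|^{1/2}}\quad(|\xi|\ge1),
 \qquad
 \mu(B(y,\rho))\le C\,\omega(1/\rho)\,\rho^d\quad(y\in\R^d,\ 0<\rho\le1),
\end{equation}
and $\supp\mu$ has a Nikodym set. The operator $M_\mu$ is not bounded from
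$L^p$ to $L^q$ for any $1\le p<\infty$ and $1\le q\le\infty$, and the averages
over the dilates of $\mu$ do not satisfy the density theorem.
\end{theoremA}

With $\omega(t)=1+\log t$, a single measure satisfies \eqref{eq:decay} for all
$a<1/2$. The exact endpoint $a=1/2$, which lies outside the question above, is
not decided here (Remark~\ref{rem:endpoint}).

\medskip\noindent\emph{Salem sets.}\
A compact set of Hausdorff dimension $s$ is a \emph{Salem set} if for every
$a<s/2$ it carries a probability measure satisfying \eqref{eq:decay}. For
$0<s<1$ put
\[
 \alpha(s):=\min\Bigl\{\frac12+s,\ \frac{7+s}8\Bigr\}<1 .
\]

\begin{theoremB}[Salem sets; Theorem~\ref{thm:salem} and
Corollary~\ref{cor:dichotomy}]
Let $d\ge1$ and $0<s\le d$. There is a Salem set of dimension $s$ in $\R^d$
with a Nikodym set if and only if $s\le1$. For $s<1$ the Salem set can be chosen
as the support of a probability measure satisfying \eqref{eq:decay} with
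$a=s/2$, and the Nikodym set $E$ so that
\[
 \dim_HE\le d-1+\alpha(s).
\]
\end{theoremB}

On the line no Nikodym set for a set of dimension $s$ has dimension below
$(1+s)/2$ (Remark~\ref{rem:lower}). Thus the bound has the correct limit, and
the correct order of approach, both as $s\to0$ and as $s\to1$.

The small size of $E$ also excludes estimates with a small loss of derivatives,
such as those of \cite{Laba}. Write $L^p_\gamma$ for the Sobolev space with norm
$\|(1-\Delta)^{\gamma/2}f\|_p$.

\begin{theoremC}[loss of derivatives; Corollary~\ref{cor:sobolev}]
Let $0<s<1$ and $1<p<\infty$. For the measure $\mu$ of Theorem~B, the operator
$M_\mu$ is not bounded from $L^p_\gamma$ to $L^p$ when
$0\le\gamma<(1-\alpha(s))/p$.
\end{theoremC}

\medskip\noindent\emph{Method and organisation.}\
The construction resembles the planar argument of Kosenko, Medina and
Yavicoli \cite[Lem.~2.2 and Thm.~2.10]{KMY}. To place a countable configuration
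$F$ on the Brownian trace $B$, they study the translation set
$\{y:y+F\subseteq B\}$. They impose the conditions one at a time on fresh
pieces of the path, keep the set of admissible translations large at each step,
and conclude with nested compact sets.

Here the translation set is the object we want. Suppose that a small set
$H\subset\R$ is invariant under a group $\Gamma$ of dilations, and let
$S=\{y:y+F\subseteq H\}$. Then $r(F+S)\subseteq H$ for $r\in\Gamma$, so $H$
contains a copy $x+rS$ for every $x\in\Gamma F$. If $H$ is periodic in $\log u$
with a short period, a finite $F$ makes $\Gamma F$ so dense that a slight
thickening of $H$ works for every $x$. The curvature of the logarithm then
gives a measure on $S$ with Fourier decay close to $|\xi|^{-1/2}$. We impose
countably many such conditions in turn. The quantity we preserve is Fourier
decay instead of Hausdorff dimension, and a jump to much higher frequencies
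takes the place of the strong Markov property.

Several ingredients are classical. Multiplying a smooth density by rapidly
oscillating factors is the method of Kaufman \cite{Kaufman} and of K\"orner's
work on the Iva\v sev-Musatov theorem \cite{KornerIM}, and random constructions
of Salem sets go back to Salem \cite{Salem}. Lemma~\ref{lem:rational} combines
Kaufman's sums over primes with the lattice example for exceptional projections
in \cite{KM}. For the use of Baire's theorem to construct Besicovitch-type sets,
see \cite{KornerBaire}.

Section~\ref{section:placement} proves the main placement step.
Section~\ref{section:periodic} gives two further steps, needed only for
Theorems~B and~C. Section~\ref{section:limit} carries out the iteration, and
Section~\ref{section:consequences} draws the consequences for maximal
operators.

\section{Placing configurations without loss of Fourier decay}
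\label{section:placement}

\subsection{Preliminaries}

We write $e(t)=e^{2\pi it}$ and $\widehat g(\xi)=\int g(y)e(-\xi\cdot y)\,dy$.
The distance from $t\in\R$ to $\Z$ is $\dZ t$, and $\pi(y)=y_1$ is the first
coordinate of $y\in\R^d$. Let $\mathcal C$ be the class of nonnegative smooth
functions with compact support in $(1,2)^d$ and positive integral. Fix a smooth
$\psi\ge0$ on $\R$, supported in $[-1,1]$ and of integral one. For $L\ge1$ put
\[
 \psi_L(t):=L\sum_{m\in\Z}\psi(L(t-m))=\sum_{k\in\Z}\widehat\psi(k/L)e(kt).
\]
This function has period one and mean one, and it vanishes unless
$\dZ t\le1/L$.

A \emph{gauge} is an unbounded function $\omega:[1,\infty)\to[1,\infty)$ with
\begin{equation}\label{eq:gauge}
 \omega(t)\le\omega(t')\le(t'/t)^{1/2}\omega(t)\qquad(1\le t\le t').
\end{equation}
In particular $t^{-1/2}\le\omega(1)/\omega(t)$. Examples are
$1+\frac12\log t$, and $t^{(1-s)/2}$ for $0<s<1$. Every nondecreasing unbounded
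$\omega_0\ge1$ dominates a gauge, namely
\begin{equation}\label{eq:minorant}
 \omega(t)=\inf_{u\ge1}\omega_0(u)\max\{1,(t/u)^{1/2}\}.
\end{equation}
Indeed, each function in the infimum satisfies \eqref{eq:gauge}, and
$\min\{\omega_0(t^{1/2}),t^{1/4}\}\le\omega(t)\le\omega_0(t)$.

For a gauge $\omega$ and an integrable function $g$ on $\R^d$ define
\[
 [g]_\omega:=\sup_{\xi\in\R^d}
 \frac{(1+|\xi|)^{1/2}}{\omega(1+|\xi|)}\,|\widehat g(\xi)|,
 \qquad
 \|g\|_\omega:=[g]_\omega+\sup_Q\frac{|\int_Qg|}{\ell^d\,\omega(1/\ell)},
\]
where $Q$ ranges over axis-parallel cubes of side $\ell\le1$. By
\eqref{eq:gauge},
\begin{equation}\label{eq:sup}
 \sup|\widehat g|\le\omega(1)[g]_\omega .
\end{equation}
Hence a nonnegative smooth $\phi'$ with $\supp\phi'\subseteq\supp\phi$ lies in
$\mathcal C$ whenever $\phi\in\mathcal C$ and $[\phi'-\phi]_\omega$ is small
enough. Constants $C$ may change from line to line and may always depend on $d$
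and $\omega$.

\begin{definition}[windows and small sets]\label{def:serve}
A \emph{window} is a pair $(I,J)$, where $I\subset\R$ is a compact interval and
$J$ is a nonempty bounded open interval with $\inf J>0$. A set $U\subseteq\R$
\emph{serves} $(I,J)$ for $K\subset\R^d$ if
\[
 \text{for every $x\in I$ there is $r\in J$ with }x+r\pi(K)\subseteq U .
\]
For $0<\alpha\le1$ and $0<\eps<1$, we call $U$ \emph{$(\alpha,\eps)$-small} if
it is a union of $P$ open intervals of a common length $\delta<\eps$, with
$P\delta^\alpha<\eps$.
\end{definition}

A set serving a window for $K$ also serves it for every subset of $K$. An
$(\alpha,\eps)$-small set has Lebesgue measure less than $\eps$.

\subsection{One oscillating factor}

We use van der Corput's lemma in the following form
\cite[Ch.~VIII, \S1.2]{SteinBook}: if $\Theta$ is real and smooth with
$|\Theta''|\ge m>0$ on $[1,2]$, and $w\in C_c^\infty((1,2))$, then
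$|\int w\,e(\Theta)|\le Cm^{-1/2}\int|w'|$.

\begin{lemma}[cost of a curved phase]\label{lem:chirp}
Let $\phi\in\mathcal C$ and $A,\Lambda\ge1$. Let $\Phi$ be real and smooth on
$[1,2]$ with $|\Phi'|,|\Phi''|\le A\Lambda$, and put
$g(y)=\phi(y)e(\Phi(y_1))$.
\begin{enumerate}[label=\normalfont(\alph*)]
\item We have $\|g\|_\omega\le C\Lambda^{1/2}$.
\item If also $|\Phi'|,|\Phi''|\ge\Lambda/A$ on $[1,2]$, then
$\|g\|_\omega\le C/\omega(\Lambda)$.
\end{enumerate}
The constants depend on $\phi$ and $A$, but not on $\Lambda$ or $\Phi$.
\end{lemma}

\begin{proof}
If $|\Phi'-\xi_1|\ge m\ge\Lambda/(2A)$ on $[1,2]$, one integration by parts in
$y_1$ gives
\begin{equation}\label{eq:parts}
 |\widehat g(\xi)|\le C(m^{-1}+\Lambda m^{-2})\le C/m .
\end{equation}

\emph{High frequencies.} Let $|\xi|\ge4A\Lambda$. If $|\xi_1|\ge|\xi|/2$, then
\eqref{eq:parts} applies with $m=|\xi|/4$. Otherwise we integrate by parts in
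the variables $y_2,\dots,y_d$, on which $\Phi$ does not depend. In both cases
$|\widehat g(\xi)|\le C/|\xi|$, so these frequencies contribute at most
$C\Lambda^{-1/2}\le C/\omega(\Lambda)$ to $[g]_\omega$. Together with the
trivial bounds $|\widehat g|\le C$ and $|\int_Qg|\le C\ell^d$, this proves (a).
Assume now the hypothesis of (b).

\emph{Low and middle frequencies.} If $|\xi|\le\Lambda/(2A)$, then
\eqref{eq:parts} gives $|\widehat g(\xi)|\le C/\Lambda$, and the contribution is
again at most $C\Lambda^{-1/2}$. If $\Lambda/(2A)\le|\xi|\le4A\Lambda$, van der
Corput's lemma in $y_1$ gives $|\widehat g(\xi)|\le C\Lambda^{-1/2}$. In this
range $\omega(\Lambda)\le(2A)^{1/2}\omega(1+|\xi|)$ by \eqref{eq:gauge}, so the
contribution is at most $C/\omega(\Lambda)$.

\emph{Cubes.} If $\ell\le1/\Lambda$, use $|\int_Qg|\le C\ell^d$ and
$\omega(1/\ell)\ge\omega(\Lambda)$. If $\ell>1/\Lambda$, integration by parts in
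$y_1$, now with boundary terms, gives $|\int_Qg|\le C\ell^{d-1}/\Lambda$, while
$\omega(\Lambda)\le\Lambda\ell\,\omega(1/\ell)$ by \eqref{eq:gauge}. In either
case the quotient in the definition of $\|g\|_\omega$ is at most
$C/\omega(\Lambda)$.
\end{proof}

\subsection{Translation sets in a multiplicatively periodic set}

Let $N\ge1$ be an integer, let $D,\tau\ge1$, and put $\lambda:=N^3D^2$. Define
\begin{align*}
 H&:=\{u>0:\dZ{\lambda\log u}\le4/N\},\\
 \Gamma&:=\{r>0:\dZ{\lambda\log r}\le1/N\},\\
 F&:=\{\tau+jD/\lambda:j=0,1,\dots,N-1\},\\
 S&:=\{y\in[1,2]:\dZ{\lambda\log(y+\tau)}\le1/N,\
        \dZ{D/(y+\tau)}\le1/N^2\}.
\end{align*}
Although $F$ has $N$ points, the two conditions defining $S$ suffice to place
all of $y+F$ in $H$. This economy is what produces Nikodym sets of dimension
less than $d$.

\begin{lemma}[translation set]\label{lem:translation}
Suppose that $D/\tau\in\Z+1/N$. Then:
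\begin{enumerate}[label=\normalfont(\alph*)]
\item $r(F+S)\subseteq H$ for every $r\in\Gamma$;
\item every $v>0$ can be written as $v=rb$ with $r\in\Gamma$ and $b\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z\ge1$ and $0\le j<N$, the inequality $|\log(1+t)-t|\le t^2/2$, valid for
$t\ge0$, gives
\begin{equation}\label{eq:taylor}
 \Bigl|\lambda\log\Bigl(z+\frac{jD}\lambda\Bigr)-\lambda\log z-\frac{jD}z\Bigr|
 \le\frac{j^2D^2}{2\lambda}\le\frac1{2N}.
\end{equation}
For (a), take $z=y+\tau$ with $y\in S$. Then $\dZ{\lambda\log z}\le1/N$ and
$\dZ{jD/z}\le j/N^2\le1/N$. Hence $\dZ{\lambda\log(y+b)}\le3/N$ for every
$b\in F$, and multiplication by $r\in\Gamma$ adds at most $1/N$.

For (b), choose $j\in\{0,\dots,N-1\}$ with
$\dZ{\lambda\log(v/\tau)-j/N}\le1/(2N)$, and put $b=\tau+jD/\lambda$. Since
$jD/\tau\in\Z+j/N$, estimate \eqref{eq:taylor} with $z=\tau$ gives
$\dZ{\lambda\log(v/b)}\le1/N$. Thus $v/b\in\Gamma$.
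\end{proof}

We next estimate the cost of concentrating a density on $S$. For
$y\in[1,2]^d$ put
\begin{equation}\label{eq:G}
 G(y):=\psi_N\bigl(\lambda\log(y_1+\tau)\bigr)\,
       \psi_{N^2}\bigl(D/(y_1+\tau)\bigr).
\end{equation}
This function is smooth and nonnegative, and it vanishes unless $y_1\in S$.

\begin{lemma}[cost of the translation set]\label{lem:cost}
For every $\phi\in\mathcal C$,
\[
 \|\phi G-\phi\|_\omega\le
 C\Bigl(\frac{N^2}{\omega(N^2D)}+\frac{N^3}{\omega(N^4D^2)}+\frac1D\Bigr),
\]
where $C$ depends on $\phi$ and $\tau$, but not on $N$ or $D$.
\end{lemma}

\begin{proof}
With $z=y_1+\tau\in[2,\tau+2]$, we have the uniformly convergent expansion
\[
 G-1=\sum_{(k,l)\ne(0,0)}\widehat\psi(k/N)\,\widehat\psi(l/N^2)\,e(\Phi_{k,l}),
 \qquad \Phi_{k,l}=k\lambda\log z+\frac{lD}z .
\]
We estimate the norm term by term, using
\[
 \Phi_{k,l}'=\frac{k\lambda}z-\frac{lD}{z^2},\qquad
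 \Phi_{k,l}''=-\frac{k\lambda}{z^2}+\frac{2lD}{z^3}.
\]
For $L,T\ge1$ and $m\in\Z\setminus\{0\}$, condition \eqref{eq:gauge} gives
$\omega(|m|T)\ge\min\{1,(|m|/L)^{1/2}\}\,\omega(LT)$. Since $\widehat\psi$
decays rapidly, it follows that
\begin{equation}\label{eq:sums}
 \sum_{m\in\Z}|\widehat\psi(m/L)|\le CL,\qquad
 \sum_{m\ne0}\frac{|\widehat\psi(m/L)|}{\omega(|m|T)}\le\frac{CL}{\omega(LT)}.
\end{equation}
In the three cases below, the constant $A$ of Lemma~\ref{lem:chirp} depends
only on $\tau$.

\emph{Terms with $k=0$.} Lemma~\ref{lem:chirp}(b) applies with $\Lambda=|l|D$.
By \eqref{eq:sums}, these terms contribute at most $CN^2/\omega(N^2D)$.

\emph{Terms with $k\ne0$ and $|l|D\le|k|\lambda/2$.} Because $z\ge2$, the second
summand in each derivative is at most half of the first in absolute value. So
Lemma~\ref{lem:chirp}(b) applies with $\Lambda=|k|\lambda$. By \eqref{eq:sums},
these terms contribute at most
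$CN^2\cdot N/\omega(N\lambda)=CN^3/\omega(N^4D^2)$.

\emph{Terms with $k\ne0$ and $|l|D>|k|\lambda/2$.} Here $|l|>N^3D/2$, and
Lemma~\ref{lem:chirp}(a) applies with $\Lambda=|l|D$. Using
$|\widehat\psi(t)|\le C|t|^{-6}$ for the factor depending on $l$, we bound the
contribution by
\[
 CN\sum_{l>N^3D/2}(N^2/l)^6(lD)^{1/2}\le CN^{-1/2}D^{-4}\le C/D .\qedhere
\]
\end{proof}

\subsection{The placement step}

The following proposition plays the part of the intersection lemma of
\cite{KMY}. It imposes one more condition on the support at an arbitrarily
small cost.

\begin{proposition}[placement]\label{prop:placement}
Let $\omega$ be a gauge, $\phi\in\mathcal C$, $(I,J)$ a window and $0<\eps<1$.
There are $\phi'\in\mathcal C$ with
\[
 \supp\phi'\subseteq\supp\phi,\qquad\|\phi'-\phi\|_\omega<\eps,
\]
and a $(1,\eps)$-small set $U$ serving $(I,J)$ for $\supp\phi'$. If
$\omega(t)=t^{(1-s)/2}$ with $0<s<1$, and $(7+s)/8<\alpha\le1$, then $U$ can be
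taken $(\alpha,\eps)$-small.
\end{proposition}

\begin{proof}
Fix $r_0\in J$. Choose $\tau\ge1$ so large that $r_0+I/\tau\subset J$, and put
$c=-r_0\tau$. Constants may now depend on $\phi$, $I$, $J$ and $\tau$. We take
$N$ large and $D\ge1$ in $\tau(\Z+1/N)$, and set $\phi'=\phi G$ with $G$ as in
\eqref{eq:G}. Then $\pi(\supp\phi')\subseteq S$.

\emph{Placing the copies.} Let $x\in I$. The number $(x-c)/\tau$ lies in the
compact subset $r_0+I/\tau$ of $J$, so in particular $x-c>0$. By
Lemma~\ref{lem:translation}(b), $x-c=rb$ with $r\in\Gamma$ and $b\in F$. Since
$|b-\tau|\le ND/\lambda\le N^{-2}$, we have $r\in J$ once $N$ exceeds a constant
independent of $x$ and $D$. Lemma~\ref{lem:translation}(a) now gives
\[
 x+rS=c+r(b+S)\subseteq c+(H\cap V),\qquad V:=[\inf J,\ (\tau+3)\sup J].
\]
The function $\log$ is bilipschitz on $V$. Hence $H\cap V$ is a union of at
most $C\lambda$ intervals, each of length at most $C/(N\lambda)$. We may
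therefore cover $c+(H\cap V)$ by $P\le C\lambda$ open intervals of length
$\delta=1/(N\lambda)$. Their union $U$ serves $(I,J)$ for $\supp\phi'$, and
\begin{equation}\label{eq:size}
 \delta=(N^2D)^{-2},\qquad P\delta\le C/N .
\end{equation}

\emph{Choosing the parameters.} For a general gauge, first fix $N$ so large that
$C/N<\eps$ in \eqref{eq:size}, and then let $D\to\infty$. Since $\omega$ is
unbounded, Lemma~\ref{lem:cost} gives $\|\phi'-\phi\|_\omega\to0$. Also
$\delta\to0$.

For $\omega(t)=t^{(1-s)/2}$, the inequality $1-\alpha<(1-s)/8$ allows us to
choose $\theta$ with
\[
 \theta(1-s)>4,\qquad 2\theta(1-\alpha)<1 .
\]
Take $D\in\tau(\Z+1/N)$ with $N^{\theta-2}\le D\le N^{\theta-2}+\tau$, and note
that $\theta>4$. Lemma~\ref{lem:cost} and \eqref{eq:size} give
\[
 \|\phi'-\phi\|_\omega\le
 C\bigl(N^{2-\theta(1-s)/2}+N^{3-\theta(1-s)}+N^{2-\theta}\bigr),\qquad
 P\delta^\alpha\le CN^{2\theta(1-\alpha)-1}.
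\]
All four exponents are negative, so it suffices to take $N$ large.
\end{proof}

\section{Periodic factors and Hausdorff dimension}\label{section:periodic}

Throughout this section $0<s\le1$, and $\omega$ is a gauge with
$\omega(t)\ge t^{(1-s)/2}$. Only the Fourier part $[\,\cdot\,]_\omega$ of the
norm is used.

\subsection{Factors with small Fourier coefficients}

\begin{lemma}[cost of a periodic factor]\label{lem:periodic}
Let $\phi\in\mathcal C$, $\beta>s$ and $0<\delta<1/2$. Let
$G(y)=\sum_{n\in\Z^d}G_ne(n\cdot y)$ be smooth, with $G_0=1$ and
\begin{equation}\label{eq:coefficients}
 |G_n|\le C_0\,\delta^{\beta/2}\,\frac{\log(2+|n|)}{1+\delta|n|}
 \qquad(n\ne0).
\end{equation}
Then $[\phi G-\phi]_\omega\le CC_0\,\delta^{(\beta-s)/2}\log(1/\delta)$, where
$C$ depends on $\phi$.
\end{lemma}

\begin{proof}
Treating $|n|\le1/\delta$ and $|n|>1/\delta$ separately and using $s/2\le1/2$,
we obtain
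\[
 (1+|n|)^{s/2}|G_n|\le\eta:=CC_0\,\delta^{(\beta-s)/2}\log(1/\delta)
 \qquad(n\ne0).
\]
The Fourier transform of $\phi G-\phi$ at $\xi$ is
$\sum_{n\ne0}G_n\widehat\phi(\xi-n)$. Since $1+|\xi|\le(1+|n|)(1+|\xi-n|)$, the
assumption on $\omega$ gives
\[
 [\phi G-\phi]_\omega\le
 \eta\sup_\xi\sum_{n}(1+|\xi-n|)^{s/2}|\widehat\phi(\xi-n)|\le C\eta .\qedhere
\]
\end{proof}

\subsection{Reducing the dimension of the support}

\begin{lemma}[thinning]\label{lem:thinning}
Let $\phi\in\mathcal C$, $s'>s$ and $0<\eps<1$. There is $\phi'\in\mathcal C$
with $\supp\phi'\subseteq\supp\phi$ and $[\phi'-\phi]_\omega<\eps$ whose support
is covered by $P$ balls of radius $\delta<\eps$, with $P\delta^{s'}<\eps$.
\end{lemma}

\begin{proof}
Fix $s<\beta<s'$. For small $\delta$ put $Z=\lceil\delta^{-\beta}\rceil$, and
let $v_1,\dots,v_Z$ be independent uniform points of $[0,1)^d$. Hoeffding's
inequality, applied to real and imaginary parts, gives for
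$n\in\Z^d\setminus\{0\}$ and $u>0$
\[
 \mathbb P\Bigl(\Bigl|\frac1Z\sum_{i=1}^Ze(-n\cdot v_i)\Bigr|>u\Bigr)
 \le4e^{-Zu^2/4}.
\]
Take $u^2=A\log(2+|n|)/Z$, with $A=A(d)$ so large that these probabilities have
sum less than one. Fix points for which none of the events occurs. Let
$\Psi\ge0$ be smooth, supported in the unit ball and of integral one, and put
\[
 G(y)=\frac1Z\sum_{i=1}^Z\sum_{m\in\Z^d}\delta^{-d}
 \Psi\Bigl(\frac{y-v_i-m}\delta\Bigr).
\]
Then $G_n=\widehat\Psi(\delta n)Z^{-1}\sum_ie(-n\cdot v_i)$, so $G_0=1$ and
\eqref{eq:coefficients} holds with $C_0$ independent of $\delta$. The support of
$\phi'=\phi G$ is covered by $P\le3^dZ$ closed balls of radius $\delta$. As
$\delta\to0$ we have $P\delta^{s'}\to0$, and $[\phi'-\phi]_\omega\to0$ by
Lemma~\ref{lem:periodic}.
\end{proof}

\subsection{Rational placement}

For small $s$, a placement step based on rational numbers gives smaller sets
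$U$ than Proposition~\ref{prop:placement}.

\begin{lemma}[rational placement]\label{lem:rational}
Suppose that $\frac12+s<\alpha\le1$. Let $\phi\in\mathcal C$, let $(I,J)$ be a
window and let $0<\eps<1$. There are $\phi'\in\mathcal C$ with
$\supp\phi'\subseteq\supp\phi$ and $[\phi'-\phi]_\omega<\eps$, and an
$(\alpha,\eps)$-small set serving $(I,J)$ for $\supp\phi'$.
\end{lemma}

\begin{proof}
Fix $s<\beta<\alpha-\frac12$. By Dirichlet's theorem there are reduced fractions
$h'/h$ with $|\sqrt2-h'/h|<h^{-2}$ and $h$ arbitrarily large. Put
\[
 \delta=h^{-2},\qquad M=\frac{2h}{\Leb(J)},\qquad Y=\delta^{-\beta/2},\qquad
 L=\frac1{\delta Y}.
\]
Let $\Pi$ be the set of primes in $[Y,2Y]$. By Chebyshev's estimate,
$\#\Pi\ge Y/(C\log Y)$ for large $h$. Define $\phi'=\phi G$, where
\[
 G(y)=\frac1{\#\Pi}\sum_{p\in\Pi}\psi_L\bigl(p(y_1+\sqrt2)\bigr).
\]

\emph{The cost.} We have $G_0=1$, and $G_n=0$ unless $n=(m,0,\dots,0)$. A
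nonzero integer $m$ has at most $\log|m|/\log Y$ divisors in $\Pi$, and
$|m|/(pL)\ge\delta|m|/2$ for $p\in\Pi$. Hence
\[
 |G_{(m,0,\dots,0)}|\le\frac1{\#\Pi}\sum_{p\in\Pi,\ p\mid m}
 \Bigl|\widehat\psi\Bigl(\frac m{pL}\Bigr)\Bigr|
 \le\frac CY\,\frac{\log(2+|m|)}{1+\delta|m|}.
\]
This is \eqref{eq:coefficients}, so $[\phi'-\phi]_\omega\to0$ as $h\to\infty$.

\emph{Placing the copies.} Let $x\in I$. The interval $MJ$ contains $h$
consecutive integers. For $0\le j<h$, the number $j\sqrt2$ is within $1/h$ of
$jh'/h$, and these fractions run through all multiples of $1/h$ modulo one. So
there are integers $b\in MJ$ and $m$ with $|Mx-b\sqrt2-m|\le2/h$. Put
$r=b/M\in J$. If $y\in\supp\phi'$, then $|y_1+\sqrt2-k/p|\le1/(Lp)\le\delta$ for
some $p\in\Pi$ and $k\in\Z$. Therefore
\[
 x+ry_1=\frac{Mx-b\sqrt2}M+r(y_1+\sqrt2)=\frac{mp+bk}{Mp}+O(\delta),
\]
with an implied constant depending only on $J$. All these points lie in a
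bounded interval depending only on the window. For each $p\in\Pi$, that
interval meets the $O(\delta)$-neighbourhoods of at most $CMY$ points of
$(Mp)^{-1}\Z$. Thus the window is served by a union of
$P\le CMY^2\le C\delta^{-1/2-\beta}$ open intervals of length $\delta$. Finally
$P\delta^\alpha\to0$ as $h\to\infty$.
\end{proof}

\section{Countably many conditions}\label{section:limit}

\subsection{Nested supports and a residual set of dilations}

Fix a gauge $\omega$ and put $\eps_n=2^{-n-1}/\omega(1)$ for $n\ge1$. Let
$(I_n,J_n)_{n\ge1}$ be a sequence in which every window of the form
$([-m,m],(r_1,r_2))$, with $m\in\N$ and $r_1,r_2$ rational, appears infinitely
often.

\begin{lemma}[limit measure]\label{lem:limit}
Let $\phi_0,\phi_1,\ldots\in\mathcal C$ have decreasing supports. Suppose that
$\int\phi_0=1$ and $[\phi_n-\phi_{n-1}]_\omega\le\eps_n$ for $n\ge1$. Then there
is a probability measure $\mu$ with $\supp\mu\subseteq\bigcap_n\supp\phi_n$ and
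\[
 |\widehat\mu(\xi)|\le C\omega(1+|\xi|)(1+|\xi|)^{-1/2}.
\]
If also $\|\phi_n-\phi_{n-1}\|_\omega\le\eps_n$ for $n\ge1$, then
$\mu(Q)\le C\ell^d\omega(1/\ell)$ for every open axis-parallel cube $Q$ of side
$\ell\le1$.
\end{lemma}

\begin{proof}
By \eqref{eq:sup}, the functions $\widehat\phi_n$ converge uniformly and
$\frac12\le\int\phi_n\le\frac32$. The positive measures $\phi_n(y)\,dy$ on
$[1,2]^d$ therefore converge weakly to a measure $\nu$ of mass at least
$\frac12$. It is carried by each of the compact sets $\supp\phi_n$. Since
$\|\phi_0\|_\omega<\infty$, the quantities $[\phi_n]_\omega$ are bounded, and
the Fourier estimate passes to the limit. Under the additional hypothesis the
norms $\|\phi_n\|_\omega$ are bounded too, and
$\nu(Q)\le\liminf_n\int_Q\phi_n$ for open $Q$. Let $\mu$ be the normalisation
of $\nu$.
\end{proof}

\begin{lemma}[residual dilations]\label{lem:baire}
Let $K\subset\R^d$ be compact and let $\alpha_n\in(0,1]$ converge to $\alpha$.
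Suppose that for every $n$ an $(\alpha_n,\eps_n)$-small set $U_n$ serves
$(I_n,J_n)$ for $K$. Put
\[
 V_m:=\bigcup_{n\ge m}U_n,\qquad
 E:=\Bigl(\bigcap_{m\ge1}V_m\Bigr)\times\R^{d-1}.
\]
Then $E$ is Lebesgue null and $\dim_HE\le d-1+\alpha$. For every $x\in\R^d$, the
set $\{r>0:x+rK\subseteq E\}$ is a dense $G_\delta$ subset of $(0,\infty)$.
\end{lemma}

\begin{proof}
We have $\Leb(V_m)\le\sum_{n\ge m}\eps_n\to0$, so $E$ is null. Let $U_n$ consist
of $P_n$ intervals of length $\delta_n$, and let $\alpha'>\alpha$ and $R\ge1$.
The set $U_n\times[-R,R]^{d-1}$ is covered by $C_RP_n\delta_n^{1-d}$ cubes of
side $\delta_n$. For large $m$,
\[
 \sum_{n\ge m}P_n\delta_n^{1-d}\,\delta_n^{d-1+\alpha'}
 \le\sum_{n\ge m}P_n\delta_n^{\alpha_n}\le\sum_{n\ge m}\eps_n ,
\]
which tends to zero. Hence $E$ has zero $(d-1+\alpha')$-dimensional Hausdorff
measure, and the dimension bound follows.

Fix $x\in\R^d$ and let $R_m=\{r>0:x_1+r\pi(K)\subseteq V_m\}$. This set is open,
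because $\pi(K)$ is compact and $V_m$ is open. Given rationals $0<r_1<r_2$,
there is $n\ge m$ with $x_1\in I_n$ and $J_n=(r_1,r_2)$. Since $U_n$ serves this
window, $R_m$ meets $(r_1,r_2)$. Thus each $R_m$ is dense. By Baire's theorem so
is $\bigcap_mR_m=\{r>0:x+rK\subseteq E\}$.
\end{proof}

\subsection{The two constructions}

\begin{theorem}[measures at the threshold]\label{thm:threshold}
Let $d\ge1$ and let $\omega:[1,\infty)\to[1,\infty)$ be nondecreasing and
unbounded. There are a probability measure $\mu$ on $[1,2]^d$ satisfying
\eqref{eq:A} and a Lebesgue-null set $E$ such that, for every $x\in\R^d$, the
inclusion $x+r\supp\mu\subseteq E$ holds for a dense $G_\delta$ set of $r>0$.
\end{theorem}

\begin{proof}
By \eqref{eq:minorant} we may assume that $\omega$ is a gauge. Start with any
$\phi_0\in\mathcal C$ of integral one. Given $\phi_{n-1}$, apply
Proposition~\ref{prop:placement} with the window $(I_n,J_n)$ and
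$\eps=\eps_n$. It yields $\phi_n\in\mathcal C$ with
$\supp\phi_n\subseteq\supp\phi_{n-1}$ and
$\|\phi_n-\phi_{n-1}\|_\omega<\eps_n$, and a $(1,\eps_n)$-small set $U_n$ serving
$(I_n,J_n)$ for $\supp\phi_n$.

Let $\mu$ be given by Lemma~\ref{lem:limit}. It satisfies \eqref{eq:A}, because
$\omega(1+t)\le\sqrt2\,\omega(t)$ for $t\ge1$ and a ball of radius $\rho$ is
covered by boundedly many open cubes of side $\rho$. Since
$\supp\mu\subseteq\supp\phi_n$, each $U_n$ serves its window for $\supp\mu$.
Apply Lemma~\ref{lem:baire} with $\alpha_n=1$.
\end{proof}

\begin{theorem}[Salem sets with Nikodym sets]\label{thm:salem}
Let $d\ge1$ and $0<s\le1$. There is a probability measure $\mu$ whose support
$K\subset[1,2]^d$ is a Salem set of dimension $s$ and has a Nikodym set $E$. If
$s<1$, then $\mu$ satisfies \eqref{eq:decay} with $a=s/2$, and
$\dim_HE\le d-1+\alpha(s)$.
\end{theorem}

\begin{proof}
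If $s<1$, let $\omega(t)=t^{(1-s)/2}$ and $\alpha_n=\min\{1,\alpha(s)+1/n\}$. If
$s=1$, let $\omega(t)=1+\frac12\log t$ and $\alpha_n=1$. Start with
$\phi_0\in\mathcal C$ of integral one, and obtain $\phi_n$ from $\phi_{n-1}$ in
two steps, each with $\eps=\eps_n/2$.

The first step produces an $(\alpha_n,\eps_n)$-small set $U_n$ serving
$(I_n,J_n)$. For this we use Lemma~\ref{lem:rational} when $s<3/7$, in which
case $\alpha(s)=\frac12+s$, and Proposition~\ref{prop:placement} when
$s\ge3/7$. The second step is Lemma~\ref{lem:thinning} with $s'=s+1/n$. The
supports decrease and $[\phi_n-\phi_{n-1}]_\omega<\eps_n$, so
Lemma~\ref{lem:limit} gives a probability measure $\mu$. It satisfies
\eqref{eq:decay} with $a=s/2$ if $s<1$, and with every $a<1/2$ if $s=1$.

Put $K=\supp\mu$. A measure satisfying \eqref{eq:decay} has support of Hausdorff
dimension at least $\min\{2a,d\}$ \cite[\S3.6]{Mattila}, so $\dim_HK\ge s$. The
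covers from the thinning steps show that $K$ has zero $s'$-dimensional Hausdorff
measure for every $s'>s$. Hence $K$ is a Salem set of dimension $s$.
Lemma~\ref{lem:baire} provides $E$.
\end{proof}

\section{Maximal operators and other consequences}\label{section:consequences}

In this section $U_n$ and $V_m$ are the sets constructed above, and $U_n$
consists of $P_n$ intervals of length $\delta_n$.

\subsection{Maximal inequalities and the density theorem}

The failure of maximal estimates is visible on smooth functions, so it does not
depend on a choice of representatives on null sets.

\begin{lemma}[test functions]\label{lem:test}
Let $\mu$ be a measure from Theorem~\ref{thm:threshold} or
Theorem~\ref{thm:salem}. For infinitely many $n$ there is
$f_n\in C_c^\infty(\R^d)$ such that
\[
 0\le f_n\le1,\qquad|\nabla f_n|\le C/\delta_n,\qquad
 \Leb(\supp f_n)\le CP_n\delta_n,
\]
and $M_\mu f_n=1$ on $[0,1]^d$.
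\end{lemma}

\begin{proof}
Take any $n$ with $(I_n,J_n)=([-1,1],(1,2))$. Let $g_n$ be the convolution of
$\delta_n^{-1}\psi(\cdot/\delta_n)$ with the indicator of the
$\delta_n$-neighbourhood of $U_n$. Then $0\le g_n\le1$, $g_n=1$ on $U_n$,
$|g_n'|\le C/\delta_n$ and $\Leb(\supp g_n)\le5P_n\delta_n$. Put
$f_n(u)=g_n(u_1)\chi(u_2,\dots,u_d)$, where $0\le\chi\le1$ is a fixed smooth
compactly supported function equal to one on $[1,5]^{d-1}$. If $d=1$, omit
$\chi$. For each $x\in[0,1]^d$ there is $r\in(1,2)$ with
$x+r\supp\mu\subseteq U_n\times[1,5]^{d-1}$, and $f_n=1$ on this set.
\end{proof}

\begin{corollary}[failure of maximal and density theorems]\label{cor:maximal}
Let $\mu$ be a measure from Theorem~\ref{thm:threshold} or
Theorem~\ref{thm:salem}. Then $M_\mu$ is not bounded from $L^p$ to $L^q$ for any
$1\le p<\infty$ and $1\le q\le\infty$. Moreover, there is a closed set
$A\subset\R^d$ of positive Lebesgue measure with
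\[
 \liminf_{r\downarrow0}\int\mathbf1_A(x+ry)\,d\mu(y)=0
 \qquad\text{for every }x\in\R^d .
\]
\end{corollary}

\begin{proof}
The functions of Lemma~\ref{lem:test} satisfy $\|M_\mu f_n\|_q\ge1$ and
$\|f_n\|_p\le C\eps_n^{1/p}\to0$. For the second assertion take
$A=(\R\setminus V_1)\times\R^{d-1}$, which is closed and has infinite measure.
By Lemma~\ref{lem:baire}, for every $x$ the set $x+r\supp\mu$ misses $A$ for a
dense set of $r>0$.
\end{proof}

\subsection{The threshold for Salem sets}

\begin{corollary}[sharp dimension criterion]\label{cor:dichotomy}
Let $0<s\le d$. Some Salem set of dimension $s$ in $\R^d$ has a Nikodym set if
and only if $s\le1$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:salem} covers $s\le1$. If $s>1$, a Salem set $K$ of dimension
$s$ carries a probability measure $\nu$ satisfying \eqref{eq:decay} with some
$a>1/2$. Rubio de Francia's theorem then gives
$\|\mathcal M_\nu f\|_2\le C\|f\|_2$ for continuous compactly supported $f$.
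Suppose that $K$ has a Nikodym set, and enclose it in an open set $V$ of finite
measure. Choose nonnegative continuous compactly supported functions
$f_k\uparrow\mathbf1_V$. The norms $\|f_k\|_2$ are bounded, whereas
$\mathcal M_\nu f_k\uparrow1$ at every point of $\R^d$. This is a contradiction.
\end{proof}

\begin{remark}[lower bound on the line]\label{rem:lower}
Ren and Wang \cite[Thm.~1.2]{RW} proved that, for a Borel set $X\subset\R^2$ and
$0\le u\le\min\{\dim_HX,1\}$, the directions in which the projection of $X$ has
dimension less than $u$ form a set of dimension at most
$\max\{2u-\dim_HX,0\}$. Let $K\subset\R$ be compact of dimension $s>0$, and let
$E$ be a Nikodym set for $K$. We may enlarge $E$ to a $G_\delta$ set of the same
dimension. Then $X=\{(x,r):r>0,\ x+rK\subseteq E\}$ is Borel, and
$\dim_HX\ge1$. For every $y\in K$, the projection $(x,r)\mapsto x+ry$ maps $X$
into $E$. Their theorem therefore gives $\dim_HE\ge(1+s)/2$. So the infimum of
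the dimensions of Nikodym sets for Salem sets of dimension $s<1$ in $\R$ lies
between $(1+s)/2$ and $\alpha(s)$. We do not determine it exactly.
\end{remark}

\subsection{Loss of derivatives}

\begin{corollary}[failure of Sobolev estimates]\label{cor:sobolev}
Let $0<s<1$, let $\mu$ be the measure from Theorem~\ref{thm:salem}, and let
$1<p<\infty$. If $0\le\gamma<(1-\alpha(s))/p$, then $M_\mu$ is not bounded from
$L^p_\gamma$ to $L^p$.
\end{corollary}

\begin{proof}
For $0\le\gamma\le1$ we have the interpolation inequality
$\|f\|_{L^p_\gamma}\le C\|f\|_p^{1-\gamma}(\|f\|_p+\|\nabla f\|_p)^\gamma$.
Since $P_n\delta_n^{\alpha_n}<1$, the functions of Lemma~\ref{lem:test} satisfy
\[
 \|f_n\|_{L^p_\gamma}\le C\delta_n^{-\gamma}(P_n\delta_n)^{1/p}
 \le C\delta_n^{(1-\alpha_n)/p-\gamma}.
\]
The right side tends to zero, because $\alpha_n\to\alpha(s)$ and
$\delta_n\to0$. On the other hand, $\|M_\mu f_n\|_p\ge1$.
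\end{proof}

In particular the loss is at least $(1-s)/(8p)$. For comparison, under
\eqref{eq:decay} with $a=s/2$, the argument of \cite{RdF} bounds the part of the
operator at frequency $2^j$ by $C2^{j(1-s)/2}$ on $L^2$ and by $C$ on
$L^\infty$. For $p\ge2$ it thus gives the estimate, on nonnegative functions,
with any loss greater than $(1-s)/p$. The two losses differ by a factor of at
most eight.

\begin{remark}[the endpoint]\label{rem:endpoint}
Theorem~A and Rubio de Francia's theorem decide, for every $a\ne1/2$, whether
\eqref{eq:decay} forces an $L^p$ bound for some finite $p$. Our construction
needs $\omega$ to be unbounded, in order to absorb the factors $N^2$ and $N^3$
in Lemma~\ref{lem:cost}. We do not know whether \eqref{eq:decay} with $a=1/2$
implies boundedness for $p>2$. A positive answer would contain Bourgain's
circular maximal theorem.
\end{remark}

\end{document}
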